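\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\begin{center}
{\LARGE Long-Range Potts Models: Contours, First-Order Transitions and the Inverse-Square Chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the $q$-state Potts model has a first-order transition for all large $q$, for every summable, translation-invariant, ferromagnetic pair interaction on $\Z^d$, $d\ge1$, that has a phase transition at all. At the critical temperature the magnetization and the energy jump, and the disordered phase has finite susceptibility. No decay rate, regularity or reflection positivity is assumed. For the couplings $|x-y|^{-\alpha}$ this covers all $\alpha>d\ge2$, and all $1<\alpha\le2$ when $d=1$. It includes the inverse-square chain, for which a transition without latent heat had been predicted for every $q$. The theorem also holds on every amenable Cayley graph of superlinear growth. The proof uses contours, disconnected like those of Affonso, Bissacot, Endo and Handa, for two phases that are not related by a symmetry.
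\end{abstract}

\section{Introduction}

Once a lattice model is known to have a phase transition, the next problem is to find its order. The basic example of a first-order transition driven by temperature is the Potts model with many states. Its formal Hamiltonian is
\begin{equation}
H=-\sum_{\{x,y\}}J_{xy}\1_{\{\sigma_x=\sigma_y\}},\qquad \sigma_x\in\{1,\dots,q\},
\end{equation}
where $J_{xy}\ge0$ is translation invariant and summable. We determine for which couplings on $\Z^d$ the transition is of first order when $q$ is large.

For nearest-neighbour couplings and $d\ge2$, Koteck\'y and Shlosman \cite{KS} proved a first-order transition by reflection positivity. Proofs by Pirogov--Sinai theory followed in \cite{BKL,LMMRS}, and Gobron and Merola \cite{GM} treated Kac potentials of finite range. Much less is known for infinite range; see the introduction of \cite{ABFW}. Park's extension of Pirogov--Sinai theory \cite{Park} requires decay $|x-y|^{-\alpha}$ with $\alpha>3d+1$. The result closest to ours is due to Biskup, Chayes and Crawford \cite{BCC}. For each $q\ge3$ they obtain a first-order transition for reflection positive couplings that are close enough to mean field theory, such as power laws with $\alpha$ close enough to $d$. Their method rests on an infrared bound, which gives no information when $d=2$, $\alpha\ge4$, or when $d=1$, $\alpha=2$.

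In one dimension, order at low temperature was proved by Dyson \cite{Dyson} for $1<\alpha<2$ and by Fr\"ohlich and Spencer \cite{FS} for $\alpha=2$. Recently Wang, Li, Chen and Yao \cite{WLCY}, using results of Berbee \cite{Berbee} and of Hartarsky, Severo and Teixeira \cite{HST}, showed that a general ferromagnetic chain orders exactly when the energy of an interval grows at least logarithmically. For $\alpha=2$ the magnetization jumps for every $q$, by the theorem of Aizenman, Chayes, Chayes and Newman \cite{ACCN}. This does not imply a latent heat, and the order of that transition has been disputed. Cardy's renormalization group analysis \cite{Cardy} gives a transition of Kosterlitz--Thouless type for all $q$. Bayong, Diep and Dotsenko \cite{BDD} reported first-order behaviour in simulations at large $q$. Reynal and Diep \cite{RD} attributed it to finite size, and argued that the transition is not of first order for any $q$.

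Our main result, Theorem \ref{main}, contains the following statement.
\begin{quote}
\emph{If the Potts model on $\Z^d$ with couplings $J$ has a phase transition for some $q\ge2$, then for all large $q$ both its magnetization and its energy are discontinuous at the critical temperature.}
\end{quote}
In particular, the inverse-square chain has a latent heat when $q$ is large.

The heuristic reason is the following. Normalize $\sum_yJ_{xy}=1$, and let
\begin{equation}\label{surface}
F(W)=\sum_{x\in W,\ y\notin W}J_{xy}
\end{equation}
be the surface energy of a finite set $W$. The ordered and disordered phases have weights close to $e^{\beta/2}$ and $q$ per site, so they compete at $\beta\approx2\log q$. There a droplet $W$ of colour $1$ in a disordered background has relative weight about
\[
q^{-|W|}e^{\beta(|W|-F(W))/2}\approx e^{-\beta F(W)/2}.
\]
This is the weight of a droplet in a long-range Ising model at very low temperature.

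For that Ising model, Affonso, Bissacot, Endo and Handa \cite{ABEH}, building on \cite{FS}, found a Peierls argument valid for all $\alpha>d\ge2$. Their contours are disconnected, and removing one gains a fixed fraction of its surface energy. Their entropy is bounded by a \emph{total volume}, a sum over all scales of the sizes of coarse-grained descriptions, which is in turn bounded by the energy. We also use disconnected contours and their surface energy, and in one dimension we borrow the idea of a total volume. There are two main differences.

First, the separation rule that selects the contours in \cite{ABEH} is tuned to $\alpha$. We select them by conditioning, which needs no upper bound on the decay. Second, no spin flip exchanges order and disorder. We replace the flip by an upper bound on partition functions that holds for sets of every shape and follows from the FKG inequality. No cluster expansion is used.

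Section 2 defines the model and collects its thermodynamic properties. Section 3 introduces the contours and bounds their entropy. Section 4 contains the energy estimate and the proof of the theorem.

\section{Definitions and notations}

\subsection{The model}

It costs nothing to work on a countably infinite amenable group $G$ with identity $o$; the reader may keep $G=\Z^d$ in mind. Let $J_{xy}=J(x^{-1}y)$, where $J\ge0$, $J(o)=0$, $J(v)=J(v^{-1})$ and $\sum_vJ(v)=1$. We assume that the support of $J$ generates $G$. This is no restriction on $\Z^d$: the model splits into independent copies over the cosets of the subgroup generated by the support, and that subgroup is isomorphic to some $\Z^k$.

We write $W\Subset G$ for finite subsets, define $F(W)$ by \eqref{surface}, and put
\[
\psi(n)=\inf\{F(W):W\Subset G,\ |W|\ge n\}.
\]
A sequence $(\Lambda_n)$ is \emph{F\o lner} if $F(\Lambda_n)/|\Lambda_n|\to0$. Equivalently, for each $D\Subset G$, all but $o(|\Lambda_n|)$ of the sites $x\in\Lambda_n$ satisfy $xD\subset\Lambda_n$. Such sequences exist by amenability.

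For an integer $q\ge2$ and $\Lambda\Subset G$, the free and wired partition functions are
\[
Z^b(\Lambda)=\sum_{\sigma\in\{1,\dots,q\}^\Lambda}\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{xy}\1_{\{\sigma_x=\sigma_y\}}+b\,\beta\sum_{x\in\Lambda,\,y\notin\Lambda}J_{xy}\1_{\{\sigma_x=1\}}\Big),\qquad b=0,1.
\]
The corresponding Gibbs measures are $\mu^0_\Lambda$ and $\mu^1_\Lambda$. Let $U=U(\sigma)=\{x\in\Lambda:\sigma_x=1\}$, and let $\mu^1_{\Lambda,h}$ be $\mu^1_\Lambda$ reweighted by $e^{h|U|}$, for $h\ge0$.

In the Edwards--Sokal coupling, given $\sigma$, the edges $xy$ are open independently with probabilities $(1-e^{-\beta J_{xy}})\1_{\{\sigma_x=\sigma_y\}}$. The law of the edges is the random-cluster measure $\phi^b_\Lambda$. Given the edges, the clusters have independent uniform colours, except that for $b=1$ the set $\Lambda^c$ counts as one vertex of colour $1$. We write $C_x$ for the cluster of $x$ and $\E_\Lambda$ for the expectation in the coupling with $b=0$.

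We use the following standard consequences of the FKG inequality \cite{ACCN,Grimmett}. A random-cluster measure is stochastically increasing in each coupling and decreasing in $q$. Thus $\phi^0_\Lambda$ increases with $\Lambda$ to a limit $\phi^0$, and $\phi^1_\Lambda$ decreases to a limit $\phi^1\ge\phi^0$. The probability that two given spins agree increases with each coupling. The probability $\mu^1_{\Lambda,h}(\sigma_x=1)$ increases with $\beta$ and decreases with $\Lambda$. Define
\[
m(\beta)=\inf_{\Lambda\ni o}\mu^1_\Lambda(\sigma_o=1),\qquad \chi(\beta)=\sup_{\Lambda\ni o}\E_\Lambda|C_o|,\qquad \beta_c=\inf\{\beta:m(\beta)>1/q\}.
\]
The spontaneous magnetization is $M=(qm-1)/(q-1)$, and $\chi$ is the susceptibility of the free state. Both $m$ and $\chi$ are nondecreasing. As an infimum and a supremum of continuous nondecreasing functions, $m$ is right-continuous and $\chi$ is left-continuous.

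We work under one of two conditions:
\begin{itemize}
\item[\textbf{(A)}] $\displaystyle\sum_{n\ge1}\frac1{n\psi(n)}<\infty$;
\item[\textbf{(B)}] $G=\Z$ and $\displaystyle\liminf_{n\to\infty}\frac{E(n)}{\log n}>0$, where $\displaystyle E(n)=\sum_{r\ge1}\min\{r,n\}J(r)$.
\end{itemize}
These are the conditions under which percolation and order are proved in \cite{HST} and \cite{WLCY}, respectively.

\begin{lemma}\label{cases}
If $G=\Z^d$ and $\beta_c<\infty$ for some $q\ge2$, then \textbf{\upshape(A)} or \textbf{\upshape(B)} holds. If $G$ is finitely generated and not virtually cyclic, then \textbf{\upshape(A)} holds.
\end{lemma}
\begin{proof}
If $d\ge2$, the support of $J$ contains linearly independent vectors $v,w$. A coset of $\Z v$ and a coset of $\Z w$ share at most one point. So $W$ meets at least $|W|^{1/2}$ cosets of one of the two kinds, and $\psi(n)\ge\min\{J(v),J(w)\}\sqrt n$.

If $d=1$ and \textbf{(B)} fails, Berbee's theorem \cite{Berbee} says that the Ising model has a unique Gibbs measure at every temperature; see \cite[Theorem 1]{WLCY} for this formulation. By monotonicity in $q$, $\beta_c=\infty$ for every $q\ge2$.

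A finitely generated group that is not virtually cyclic has at least quadratic growth \cite{WD}. The support of $J$ contains a finite generating set, so the isoperimetric inequality of \cite{CSC} gives $\psi(n)\ge c\sqrt n$.
\end{proof}

\subsection{The pressure}

The next lemma is our substitute for a symmetry between the phases. The averaging in its proof is that of Shearer's inequality \cite{CGFS}; see also \cite{MO}.

\begin{lemma}\label{pressure}
The limit $p=p(\beta)=\lim|\Lambda_n|^{-1}\log Z^b(\Lambda_n)$ exists along F\o lner sequences and does not depend on $b$. For every $W\Subset G$,
\begin{equation}\label{shapes}
Z^0(W)\le e^{p|W|},\qquad Z^1(W)\le e^{p|W|+\beta F(W)/2}.
\end{equation}
Moreover $p\ge\max\{\log q,\beta/2\}$ and $m(\beta)\le e^{\beta/2}/q$.
\end{lemma}
\begin{proof}
The pairs that meet $W$ have total coupling $(|W|+F(W))/2$. Put
\[
f^0(W)=\log Z^0(W),\qquad f^1(W)=\log Z^1(W)-\tfrac\beta2(|W|+F(W)).
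\]
For $x\notin W$ we have
\begin{align*}
f^0(W\cup\{x\})-f^0(W)&=\log q+\int_0^1\sum_{y\in W}\beta J_{xy}\,\mu^{0,s}_{W\cup\{x\}}(\sigma_x=\sigma_y)\,ds,\\
f^1(W\cup\{x\})-f^1(W)&=-\log\mu^1_{W\cup\{x\}}(\sigma_x=1),
\end{align*}
where in $\mu^{0,s}$ the couplings at $x$ are multiplied by $s$. Both increments are nonnegative and nondecreasing in $W$.

Let $f$ be $f^0$ or $f^1$. Order $\Lambda_n$, and let $\delta_x\ge0$ be the increment of $f$ when $x$ is added to the set of its predecessors. Then $f(A)\le\sum_{x\in A}\delta_x$ for $A\subset\Lambda_n$, with equality for $A=\Lambda_n$. Each site lies in $gW$ for exactly $|W|$ elements $g$. Hence
\[
|\{g:gW\subset\Lambda_n\}|\,f(W)\le|W|\,f(\Lambda_n).
\]
It follows that $f(\Lambda_n)/|\Lambda_n|\to\sup_Wf(W)/|W|$. Call this number $p$ for $f^0$. Since $Z^0\le Z^1\le e^{\beta F}Z^0$, it equals $p-\beta/2$ for $f^1$. This proves \eqref{shapes}. The formulas for the increments give $p\ge\log q$ and $0\le p-\beta/2\le-\log m$, and the last assertions follow.
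\end{proof}

The function $p$ is convex, with $p(0)=\log q$ and slopes in $[0,1/2]$. Define the energies
\[
\mathcal U^b(\beta)=\frac12\sum_vJ(v)\lim_{\Lambda\nearrow G}\mu^b_\Lambda(\sigma_o=\sigma_v),\qquad b=0,1.
\]
The following fact is standard for finite range \cite{Grimmett}.

\begin{lemma}\label{diff}
For $\beta>0$ we have $p'_-(\beta)\le\mathcal U^0(\beta)\le\mathcal U^1(\beta)\le p'_+(\beta)$. If $p$ is differentiable at $\beta$ and $\chi(\beta)<\infty$, then $m(\beta)=1/q$.
\end{lemma}
\begin{proof}
By monotonicity in the volume and the F\o lner property, $|\Lambda_n|^{-1}\partial_\beta\log Z^b(\Lambda_n)\to\mathcal U^b$. Convexity gives the inequalities.

If $\mathcal U^0=\mathcal U^1$, the ordered measures $\phi^0\le\phi^1$ have the same one-edge marginals, so they coincide. Each event $\{x\in C_o\}$ is an increasing union of local events, so the $\phi^0$-mean of $|C_o|$ is at most $\chi$. Therefore $\sum_{D\Subset G}\phi^1(C_o=D)=1$. An edge $xy$ is open with probability at most $\beta J_{xy}$, so $\{C_o=D\}$ is approximated by local events, uniformly in $\Lambda\supset D$. Thus $\phi^1_\Lambda(C_o=D)\to\phi^1(C_o=D)$, and $\phi^1_\Lambda(o\leftrightarrow\Lambda^c)\to0$. This means $m=1/q$.
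\end{proof}

\section{Contours}

\subsection{The definition and a discussion}

The separation between the contours of \cite{ABEH} ensures that the rest of the configuration changes the surface energy of a contour only by a small fraction. We require a similar property in our definition, and identify a contour with the region it bounds.

\begin{definition}\label{contour}
Let $\ep>0$ and $U\Subset G$. A nonempty set $W\Subset G$ is an \emph{$\ep$-contour} of $U$ if
\[
\sum_{u\in W,\ v\notin W}J_{uv}\big(\1_{\{u\notin U\}}+\1_{\{v\in U\}}\big)\le8\ep F(W)\qquad\text{and}\qquad|W\setminus U|\le4\ep|W|.
\]
\end{definition}

A contour need not be connected, and there are infinitely many candidates of bounded energy through a given site. So we do not count them. A counting bound is only used to infer that, if some contour surely occurs, then one particular $W$ occurs with probability at least $e^{-CF(W)}$. We prove this statement directly in Proposition \ref{entropy}.

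\subsection{Entropy Bounds}

We measure the entropy of a set by how hard it is to predict. An unknown set $A\subset\Lambda$ is examined at sites $x_1,x_2,\ldots\in\Lambda$. A \emph{prediction rule} guesses whether $x_t\in A$, as a function of $x_t$ and of the earlier sites and true answers. This setting is Littlestone's \cite{Lit}. Predicting with a minimizer of a convex energy is an idea of Herbster and Lever \cite{HL}, and increments of effective conductance are used to count cutsets in \cite{Bassil}. Our energy has one term for each scale, like the total volume of \cite{ABEH}.

In the next lemma the couplings are arbitrary symmetric nonnegative weights on a countable set, and $F$ is their surface energy.

\begin{lemma}\label{predict}
Let $\Lambda$ be finite, with $F(\{x\})<\infty$ for $x\in\Lambda$. Suppose $F(D)\ge\psi(|D|)$ for all nonempty $D\subset\Lambda$, where $\psi>0$ is nondecreasing and $\kappa=\sum_n1/(n\psi(n))<\infty$. Then there is a prediction rule that makes at most $7000\,\kappa F(A)$ errors, for every $A\subset\Lambda$ and every sequence of sites.
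\end{lemma}
\begin{proof}
Let $\tau_0=1$ and $\tau_n=1/(12n(n+1))$ for $n\ge1$. Put $g(\tau)=1/\psi(n)$ for $\tau_n\le\tau<\tau_{n-1}$, so that $g$ is nondecreasing on $(0,1)$. Since $\log(\tau_{n-1}/\tau_n)\le4/n$, we have $\lambda:=\int_0^1g(\tau)\,d\tau/\tau\le4\kappa$. Define
\[
\Phi(t)=\lambda|t|+\int_0^1(|t|-\tau)_+\,g(\tau)\frac{d\tau}\tau,\qquad \mathcal E(\xi)=\sum_{\{u,v\}}J_{uv}\Phi(\xi(u)-\xi(v)).
\]
The function $\Phi$ is even and convex, and its slopes on $[0,\infty)$ lie in $[\lambda,2\lambda]$.

Let $P\subset A$ and $Q\subset\Lambda\setminus A$ be the sites at which errors have occurred so far. Among the functions equal to $1$ on $P$ and to $0$ on $Q\cup\Lambda^c$, fix a minimizer $\xi$ of $\mathcal E$ with values in $[0,1]$, depending only on $(P,Q)$. The rule guesses $x\in A$ when $\xi(x)>1/2$. Since $\1_A$ is always admissible, $0\le\mathcal E(\xi)\le2\lambda F(A)\le8\kappa F(A)$. It is therefore enough to show that each error raises the minimum by at least $1/864$.

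Let $\xi,\xi'$ be the minimizers before and after an error at $x$, and let $R=\Lambda\setminus(P\cup Q)$ before the error. Replacing both functions by $1-\xi,1-\xi'$ if necessary, we may assume $\xi(x)\le1/2$ and $\xi'(x)=1$. They agree outside $R$, and $\xi$ minimizes $\mathcal E$ given its values outside $R$.

Call an ordered pair $(u,v)$ \emph{descending} if $\xi(u)\ge\xi(v)$. For $D\subset R$, let $F_\downarrow(D)$ be the total coupling of the descending pairs with $u\in D$, $v\notin D$. The right derivative of $s\mapsto\mathcal E(\xi+s\1_D)$ at $0$ is nonnegative. It is also at most $2\lambda F_\downarrow(D)-\lambda(F(D)-F_\downarrow(D))$. Hence
\begin{equation}\label{down}
F_\downarrow(D)\ge F(D)/3.
\end{equation}
Since $\mathcal E((\xi+\xi')/2)\ge\mathcal E(\xi)$,
\begin{equation}\label{midpoint}
\mathcal E(\xi')-\mathcal E(\xi)\ge\sum_{\{u,v\}}J_{uv}\Delta_{uv},\qquad\Delta_{uv}=\Phi(s)+\Phi(t)-2\Phi\Big(\frac{s+t}2\Big)\ge0,
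\end{equation}
where $s=\xi(u)-\xi(v)$ and $t=\xi'(u)-\xi'(v)$.

Put $z=\xi'-\frac32\xi$. Then $z(x)\ge1/4$, and $z\le0$ outside $R$. If $(u,v)$ is descending and $z(u)>z(v)$, then $t=\frac32s+z(u)-z(v)$. Thus $0\le s\le2t/3$ and $z(u)-z(v)\le t\le1$, and
\begin{equation}\label{gain}
\Delta_{uv}=\int_s^t\min\{\tau-s,t-\tau\}\,g(\tau)\frac{d\tau}\tau\ge\frac t{36}\,g(2t/3).
\end{equation}
List the sites where $z>0$ as $y_1,\dots,y_N$, in nonincreasing order of $z$. Set $D_n=\{y_1,\dots,y_n\}\subset R$ and $\delta_n=z(y_n)-z(y_{n+1})$, with the convention $z(y_{N+1})=0$. Let $\mathcal N=\{n:\delta_n\ge3\tau_n/2\}$. As $\sum_{n\ge1}3\tau_n/2=1/8$, we have $\sum_{n\in\mathcal N}\delta_n\ge1/8$.

For a pair as in \eqref{gain}, the numbers $\delta_n$ with $u\in D_n$, $v\notin D_n$ add up to at most $t$. If such an $n$ lies in $\mathcal N$, then $g(2t/3)\ge g(\tau_n)=1/\psi(n)$. Therefore \eqref{down}, \eqref{midpoint} and \eqref{gain} give
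\[
\mathcal E(\xi')-\mathcal E(\xi)\ge\frac1{36}\sum_{n\in\mathcal N}\frac{\delta_n}{\psi(n)}F_\downarrow(D_n)\ge\frac1{108}\sum_{n\in\mathcal N}\delta_n\ge\frac1{864}.\qedhere
\]
\end{proof}

Lemma \ref{predict} suffices under \textbf{(A)}. Under \textbf{(B)} the series $\kappa$ may diverge, as it does for the inverse-square chain, and different scales must be paid for by different couplings. \emph{We assume \textbf{\upshape(B)} until the end of the proof of Proposition \ref{volume}.}

For $A\Subset\Z$ let $N_A(r)=|A\sd(A+r)|$. This function is even and subadditive in $r$, and $F(A)=\sum_{r\ge1}J(r)N_A(r)$. Since the support of $J$ generates $\Z$, subadditivity gives
\begin{equation}\label{walls}
N_A(1)\le C\,F(A).
\end{equation}
Here and below, $C$ denotes constants that depend only on $J$. A nonempty $A$ either has at least $|A|^{1/2}$ maximal intervals or contains an interval with at least $|A|^{1/2}$ points. Counting the residue classes modulo $r$ met by that interval, we obtain
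\begin{equation}\label{runs}
N_A(1)\ge|A|^{1/2}\qquad\text{or}\qquad N_A(r)\ge\min\{r,|A|^{1/2}\}\ \text{ for all }r\ge1.
\end{equation}
This observation is also used in \cite{WLCY}.

Fix $c>0$ with $E(n)\ge16c\log_2n$ for all $n$, and an integer $i_*\ge3$ with $c2^{i_*}\ge1$. For $i\ge0$ and $n\ge1$ set
\[
L_i=2^{2^i},\qquad S(n)=\sum_{1\le r\le n}rJ(r),\qquad T(n)=\sum_{r>n}J(r).
\]
Call $i$ \emph{good} if $i\le i_*$ or $S(L_i)\ge c2^i$, and \emph{bad} otherwise. Since $2c2^j\le E(L_{j-3})\le S(L_j)+L_{j-3}T(L_j)$,
\begin{equation}\label{tail}
T(L_j)\ge1/L_{j-3}\qquad\text{for every bad }j.
\end{equation}
There are infinitely many good indices. Otherwise $T(L_j)\le\sum_{k\ge j}S(L_{k+1})/L_k=O(2^j/L_j)$, which contradicts \eqref{tail}.

For a good $i$, let $i^+$ be the next good index. Let $\mathcal G$ be the set of good $i$ with $i^+\ge i+2$; all of them satisfy $i\ge3$. For $i\in\mathcal G$ and $Y\Subset\Z$, define
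\[
F_i(Y)=N_Y(1)+\sum_{i<j<i^+}\frac{w_j}{T(L_j)}\sum_{r>L_j}J(r)\,N_Y(\lfloor r/L_i\rfloor)+\frac{|Y|}{L_{i^++2}},
\]
where $w_{i+1}=1$ and $w_j=1/L_{j-2}$ for $i+2\le j<i^+$. This is the surface energy of a system of weights on $\Z$ with one extra vertex, which accounts for the last term.

\begin{lemma}\label{blocks}
For $i\in\mathcal G$ and $Y\Subset\Z$ we have $F_i(Y)\ge|Y|^{1/64}$.
\end{lemma}
\begin{proof}
Let $L=L_{i^+-1}$, so that $L_{i^++2}=L^8$. If $|Y|>L^{16}$, the last term of $F_i$ is at least $|Y|^{1/2}$. So we may assume that $1\le|Y|\le L^{16}$ and that the second alternative in \eqref{runs} holds. Put $k=|Y|^{1/16}\le L$. For $j>i$ and $r>L_j$ we have $\lfloor r/L_i\rfloor\ge L_{j-1}$. Hence the $j$-th term of $F_i$ is at least $w_j\min\{k,L_{j-1}\}$. If $k\le L_{i+1}$, the term $j=i+1$ is at least $k^{1/2}$. Otherwise choose $j$ with $L_{j-1}<k\le L_j$. Then $i+2\le j<i^+$, and that term is at least $L_{j-2}\ge k^{1/4}$.
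\end{proof}

So Lemma \ref{predict} provides, on any finite subset of $\Z$, a rule that makes at most $K_0F_i(Y)$ errors on $Y$, where $K_0=7000\sum_nn^{-65/64}$. Write $Y^{(i)}=\{x\in\Z:\lfloor x/L_i\rfloor\in Y\}$ for the union of the blocks of length $L_i$ indexed by $Y$.

\begin{definition}
A \emph{representation} of $A\Subset\Z$ expresses $A$ as the symmetric difference of finitely many distinct finite intervals $I$ and of sets $Y_i^{(i)}$, $i\in\mathcal G$, where the $Y_i$ are finite and almost all empty. Its \emph{total volume} is
\[
V=\sum_I3\log(e|I|)+\sum_{i\in\mathcal G}i\,K_0F_i(Y_i).
\]
\end{definition}

The logarithmic cost of an interval goes back to \cite{FS}; see also \cite{CFMP}. The next proposition is the counterpart of the bound on the total volume in \cite{ABEH}.

\begin{proposition}\label{volume}
Every $A\Subset\Z$ has a representation with $V\le C\,F(A)$.
\end{proposition}
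\begin{proof}
Write $n=N_A(1)$ and $\nu_i=\min_{1\le r\le L_i}N_A(r)/r$. The sequence $\nu_i$ decreases to $0$. The sum of $2^i$ over the good $i\in(i_*,j]$ is at most $2S(L_j)/c$. Summation by parts gives
\[
\sum_{i>i_*\text{ good}}2^i\nu_i\le\frac2c\sum_{j\ge0}(\nu_j-\nu_{j+1})S(L_j)=\frac2c\sum_{r\ge1}rJ(r)\,\nu_{\min\{j:L_j\ge r\}}\le\frac2cF(A).
\]
Together with \eqref{walls}, this yields
\begin{equation}\label{scales}
\sum_{i\text{ good}}2^i\big(\nu_i+n/L_i\big)\le C\,F(A).
\end{equation}

\emph{Coarse-graining.} Let $\rho_i(x)$ be the density of $A$ in $[x,x+L_{i+1})$. Put $A_i=\{\rho_i>\tau\}$, where $\tau$ is uniform in $(0,1)$. The mean of $N_{A_i}(r)$ is $\sum_x|\rho_i(x+r)-\rho_i(x)|\le N_A(r)$. For $r=1$ it equals $N_A(L_{i+1})/L_{i+1}$. Dividing $L_{i+1}=L_i^2$ with remainder by the $r$ that attains $\nu_i$, and using subadditivity, we see that this is at most $\nu_i+n/L_i$. If $x\in A\sd A_i$, then $\1_A$ is not constant on $[x,x+L_{i+1})$, so $|A\sd A_i|\le L_{i+1}n$.

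For good $i$ let $X_i=A_i\sd A_{i^+}$. We have shown that
\begin{equation}\label{pieces}
\E N_{X_i}(1)\le2(\nu_i+n/L_i),\qquad\E F(X_i)\le2F(A),\qquad|X_i|\le2L_{i^++1}n.
\end{equation}
The sets $A_i$ are eventually empty, so $A$ is the symmetric difference of $A\sd A_0$ and the $X_i$. We represent these pieces separately and cancel repeated intervals in pairs. Since $1+\log y\le y$, the maximal intervals $I$ of any $X\Subset\Z$ satisfy
\begin{equation}\label{intervals}
\sum_I\log(e|I|)\le\tfrac12N_X(1)\log R+|X|/R\qquad\text{for all }R\ge1.
\end{equation}

\emph{Pieces spanning one scale.} We represent $A\sd A_0$ by its maximal intervals. By \eqref{intervals} with $R=1$, the cost is at most $12n$. We do the same with $X_i$ when $i^+=i+1$. Taking $R=L_{i+3}$, the cost is at most $C(2^iN_{X_i}(1)+n/L_i)$.

\emph{Pieces spanning bad scales.} Let $i\in\mathcal G$, $X=X_i$ and $Y=Y_i=\{k:kL_i\in X\}$. The sets $X$ and $Y^{(i)}$ agree on each block where $\1_X$ is constant. Hence
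\[
|X\sd Y^{(i)}|\le L_iN_X(1),\qquad N_{Y^{(i)}}(1)=N_Y(1)\le N_X(1).
\]
We represent $X\sd Y^{(i)}$ by its maximal intervals. By \eqref{intervals} with $R=L_i$, the cost is at most $C2^iN_X(1)$. For $k=\lfloor r/L_i\rfloor$,
\[
L_iN_Y(k)=N_{Y^{(i)}}(kL_i)\le N_X(kL_i)+2L_iN_X(1)\le N_X(r)+3L_iN_X(1).
\]
We have $\sum_jw_j\le2$ and, by \eqref{tail}, $\sum_jw_j/T(L_j)\le L_{i-2}+1\le L_{i-1}$. Since $|Y|\le|X|$, it follows that
\[
F_i(Y)\le7N_X(1)+F(X)/L_{i-1}+2n/L_i.
\]
Adding all the costs and using \eqref{pieces}, we get
\[
\E V\le C\Big(n+\sum_{i\text{ good}}2^i(\nu_i+n/L_i)+\sum_{i\ge3}\frac{i}{L_{i-1}}F(A)\Big).
\]
By \eqref{walls} and \eqref{scales}, some $\tau$ gives $V\le C\,F(A)$.
\end{proof}

A \emph{decision tree} is a finite rooted tree in which each internal node carries a site $x$ and has two children, one for each answer to the question whether $x$ belongs to a set. No site is repeated along a branch. The depth of a leaf $\ell$ is denoted by $|\ell|$. A set \emph{fits} $\ell$ if it gives the answers that lead to $\ell$.

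\begin{proposition}\label{trees}
Assume \textbf{\upshape(A)} or \textbf{\upshape(B)}. There is $K<\infty$ with the following properties.
\begin{itemize}
\item[\upshape(i)] $\log(|W|+1)\le KF(W)$ for every $W\Subset G$.
\item[\upshape(ii)] If each leaf $\ell$ of a decision tree is assigned a finite set $W_\ell$ that fits it, then $|\ell|\le KF(W_\ell)$ for some leaf.
\end{itemize}
\end{proposition}
\begin{proof}
Assume \textbf{(A)}, and let $\kappa$ be the sum of the series. Then $\kappa\ge\log(n+1)/\psi(n)$, which gives (i). Apply Lemma \ref{predict} to a set $\Lambda$ containing all the $W_\ell$ and all the sites of the tree. Go down the tree, always taking the answer opposite to the guess of the rule. At the leaf $\ell$ reached, the rule has made $|\ell|$ errors on $W_\ell$. This gives (ii).

Assume \textbf{(B)}. Then (i) follows from \eqref{walls} and \eqref{runs}. For (ii) we encode the branches, using the device from \cite{BPS} of recording the times of errors. Take an alphabet with two kinds of letters. A pair $(s,s')$ of nonnegative integers has cost $3\log(e(s+s'+1))$, and an index $i\in\mathcal G$ has cost $i$. Then
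\[
\sum_{\text{letters}}e^{-\text{cost}}\le e^{-3}\sum_{n\ge1}n^{-2}+\sum_{i\ge3}e^{-i}<\frac13.
\]
Choose for each $W_\ell$ a representation with total volume $V_\ell\le CF(W_\ell)$. For each $i\in\mathcal G$ fix one prediction rule for $F_i$, on a finite set large enough for all these representations and all the sites of the tree.

Let $x_1,\dots,x_{|\ell|}$ be the sites on the branch of $\ell$. We define finite sets of letters $a_1,\dots,a_{|\ell|}$ from the representation of $W_\ell$. For each interval $I$ that the branch meets for the first time at $x_t$, put $(x_t-\min I,\max I-x_t)$ in $a_t$. Run the $i$-th rule on $Y_i$ along the sites $\lfloor x_t/L_i\rfloor$, and put $i$ in $a_t$ when it errs at step $t$. The total cost of this word is at most $V_\ell$.

The sites $x_1,\dots,x_t$ and the sets $a_1,\dots,a_t$ determine which intervals contain $x_t$, and whether $x_t\in Y_i^{(i)}$ for each $i$. So they determine whether $x_t\in W_\ell$, and hence the next node. It follows that the word of a leaf is never a prefix of the word of another leaf.

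Now sample independent finite sets of letters, with probabilities proportional to $e^{-\text{cost}}$. The normalizing constant is $\prod(1+e^{-\text{cost}})\le e^{1/3}$. The events that the sample begins with the word of $\ell$ are disjoint, so
\[
\sum_\ell e^{-|\ell|/3-V_\ell}\le1=\sum_\ell2^{-|\ell|}.
\]
Some leaf therefore satisfies $(\log2-1/3)|\ell|\le V_\ell\le CF(W_\ell)$.
\end{proof}

We can now prove the entropy bound.

\begin{proposition}\label{entropy}
Assume \textbf{\upshape(A)} or \textbf{\upshape(B)}, and let $0<\ep<1/2$ and $x\in\Lambda\Subset G$. Let $U$ be a random subset of $\Lambda$ that contains $x$ almost surely, under an arbitrary probability measure $\Q$. Then there is a deterministic set $W$, with $x\in W\subset\Lambda$, such that
\[
\Q(W\text{ is an $\ep$-contour of }U)\ge\tfrac12\,\ep^{KF(W)}.
\]
\end{proposition}
\begin{proof}
We build a decision tree from the root down. At a node, condition $\Q$ on the answers that lead to it. If some site belongs to $U$ with conditional probability in $[\ep,1-\ep]$, ask about that site. Otherwise the node is a leaf $\ell$, and we let $W_\ell$ be the set of sites whose conditional probability exceeds $1-\ep$.

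No site is repeated, so the tree is finite. Each $W_\ell$ fits $\ell$ and contains $x$, and the leaf $\ell$ has probability at least $\ep^{|\ell|}$. Choose $\ell$ by Proposition \ref{trees} and put $W=W_\ell$. Given this leaf, every site lies in $U\sd W$ with probability less than $\ep$. By Markov's inequality, each of the two conditions in Definition \ref{contour} fails with conditional probability at most $1/4$.
\end{proof}

\section{Phase Transition}

\begin{theorem}\label{main}
Assume \textbf{\upshape(A)} or \textbf{\upshape(B)}. By Lemma \ref{cases}, this covers every coupling on $\Z^d$ that has a phase transition, and every coupling on a finitely generated amenable group that is not virtually cyclic. There is $q_0$ such that, for every $q\ge q_0$, we have $0<\beta_c<\infty$ and
\begin{itemize}
\item the magnetization jumps: $M(\beta_c)>0$;
\item the susceptibility of the free state is finite: $\chi(\beta_c)<\infty$;
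\item there is a latent heat: $p'_-(\beta_c)<p'_+(\beta_c)$.
\end{itemize}
As $q\to\infty$, $M(\beta_c)\to1$. If $G=\Z^d$, then also
\[
\chi(\beta_c)\to1,\qquad p'_+(\beta_c)-p'_-(\beta_c)\to\frac12,\qquad\frac{\beta_c}{2\log q}\to1.
\]
\end{theorem}

We first choose volumes in which removing any set lowers $\log Z^0$ by nearly its full bulk share.

\begin{lemma}\label{goodvolume}
For every $a>0$ and $D\Subset G$ there is $\Lambda\Subset G$ with $D\subset\Lambda$ and
\begin{equation}\label{stable}
Z^0(\Lambda\setminus W)\le e^{-(p-a)|W|}Z^0(\Lambda)\qquad\text{for all }W\subset\Lambda.
\end{equation}
\end{lemma}
\begin{proof}
Let $(\Lambda_n)$ be F\o lner, and let $\Lambda$ maximize $\log Z^0(\Lambda)-(p-a)|\Lambda|$ among the subsets of $\Lambda_n$. Then \eqref{stable} holds. The maximum is at least $(a-o(1))|\Lambda_n|$, and by \eqref{shapes} it is at most $a|\Lambda|$. Hence $|\Lambda_n\setminus\Lambda|=o(|\Lambda_n|)$, and for large $n$ the set $\Lambda$ contains a translate of $D$. Translating $\Lambda$ finishes the proof.
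\end{proof}

The energy estimate holds for all $q$ and $\beta$. Let $\Omega_W$ be the event that $W$ is an $\ep$-contour of the set $U$ of sites of colour $1$. Let $\mathcal D_W$ be the event $|W\setminus U|\le4\ep|W|$, and put $\chi_\Lambda=\max_{x\in\Lambda}\E_\Lambda|C_x|$.

\begin{proposition}\label{energy}
If $\Lambda$ satisfies \eqref{stable} and $x\in W\subset\Lambda$, then
\[
\E_\Lambda\big[(|C_x|-1)\1_{\{\sigma_x=1\}}\1_{\Omega_W}\big]\le e^{-(\frac12-16\ep)\beta F(W)+a|W|}\,\mu^1_W(\mathcal D_W)\Big(|W|-1+\beta F(W)\frac{\chi_\Lambda}q\Big).
\]
\end{proposition}
\begin{proof}
For $v\in\Lambda\setminus W$, let $C'_v$ be the cluster of $v$ formed by the open edges inside $\Lambda\setminus W$. Considering the last exit from $W$ of an open path starting at $x$, we see that on $\{\sigma_x=1\}$
\[
|C_x|\le|W|+\sum_{u\in W,\ v\in\Lambda\setminus W}\1_{\{uv\text{ open}\}}\1_{\{\sigma_v=1\}}|C'_v|.
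\]
Given $\sigma$ and the edges inside $\Lambda\setminus W$, the edge $uv$ is open with probability at most $\beta J_{uv}$. So the expectation in the statement is at most $\E_\Lambda[X\1_{\Omega_W}]$, where
\[
X=|W|-1+\beta\sum_{u\in W,\ v\in\Lambda\setminus W}J_{uv}\1_{\{\sigma_v=1\}}|C'_v|.
\]
The variable $X$ depends only on the spins and edges in $\Lambda\setminus W$. Since the colours of the clusters are uniform and $\phi^0_{\Lambda\setminus W}\le\phi^0_\Lambda$,
\[
\E_{\Lambda\setminus W}[X]\le|W|-1+\beta F(W)\chi_\Lambda/q.
\]

We now cut the system along the boundary of $W$ and give $W$ the wired boundary condition. Set
\[
\Theta(\sigma)=\sum_{u\in W,\ v\notin W}J_{uv}\big(\1_{\{\sigma_u=1\}}-\1_{\{v\in\Lambda,\ \sigma_u=\sigma_v\}}\big).
\]
By the definition of the Gibbs measures,
\[
\mu^0_\Lambda(\sigma)=e^{-\beta\Theta(\sigma)}\,\frac{Z^1(W)Z^0(\Lambda\setminus W)}{Z^0(\Lambda)}\,\mu^1_W(\sigma_W)\,\mu^0_{\Lambda\setminus W}(\sigma_{\Lambda\setminus W}).
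\]
By \eqref{shapes} and \eqref{stable}, the quotient is at most $e^{\beta F(W)/2+a|W|}$. In $\Theta$, the bracket equals $1$ when $u\in U$ and $v\notin U$, and it is at least $-1$ otherwise. So $\Theta\ge(1-16\ep)F(W)$ on $\Omega_W$. Finally, $\Omega_W\subset\mathcal D_W$, and the law of the edges inside $\Lambda\setminus W$ given the spins is unchanged by the cut. Therefore
\[
\E_\Lambda[X\1_{\Omega_W}]\le e^{-(\frac12-16\ep)\beta F(W)+a|W|}\,\mu^1_W(\mathcal D_W)\,\E_{\Lambda\setminus W}[X].\qedhere
\]
\end{proof}

The Peierls argument now gives a dichotomy. Its threshold does not depend on $q$.

\begin{proposition}\label{dichotomy}
Assume \textbf{\upshape(A)} or \textbf{\upshape(B)}, let $0<\ep\le1/100$, and put $\gamma=\frac12-17\ep$. There is $\beta_*=\beta_*(\ep,K)$ such that, for all $\beta\ge\beta_*$ and $q\ge2$, either $m(\beta)\ge1-4\ep$ or
\begin{equation}\label{chi}
\chi(\beta)\le1+2qe^{-\gamma\beta\psi(2)}+2e^{-\gamma\beta\psi(1)}.
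\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{trees}(i), $\psi(1)\ge(\log2)/K$. Choose $\beta_*$ so that, for all $\beta\ge\beta_*$ and $s\ge(\log2)/K$,
\begin{equation}\label{betastar}
2\ep^{-Ks}e^s\max\{e^{Ks},\beta s\}\le e^{\ep\beta s}\qquad\text{and}\qquad e^{-\gamma\beta s}\le1/2.
\end{equation}
Let $D_k\nearrow G$ be finite sets, and let $\Lambda_k$ be given by Lemma \ref{goodvolume} with $a=1/k$ and $D=D_k$. Write $\chi_k=\chi_{\Lambda_k}$. Then $\chi_k\to\chi(\beta)\in(1,\infty]$, so we may assume that $\chi_k-1$ is bounded away from zero.

Let $x\in\Lambda_k$ attain $\chi_k$. Under $\E_{\Lambda_k}$ the variable $(|C_x|-1)\1_{\{\sigma_x=1\}}$ has mean $(\chi_k-1)/q$. Let $\Q$ be the probability measure with density proportional to it. Proposition \ref{entropy} gives a set $W=W_k$ with $\Q(\Omega_W)\ge\frac12\ep^{KF(W)}$. By Proposition \ref{energy},
\begin{equation}\label{key}
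\chi_k-1\le2\ep^{-KF(W)}e^{-(\frac12-16\ep)\beta F(W)+|W|/k}\,\mu^1_W(\mathcal D_W)\big(q(|W|-1)+\beta F(W)\chi_k\big).
\end{equation}

\textbf{(i)} \emph{Case $|W_k|\le kF(W_k)$ for infinitely many $k$.} For these $k$, the bound $|W|\le e^{KF(W)}$ and \eqref{betastar} turn \eqref{key} into
\[
\chi_k-1\le e^{-\gamma\beta F(W)}\big(q\1_{\{|W|\ge2\}}+\chi_k\big)\le qe^{-\gamma\beta\psi(2)}+e^{-\gamma\beta\psi(1)}+\tfrac12(\chi_k-1).
\]
Letting $k\to\infty$ gives \eqref{chi}.

\textbf{(ii)} \emph{Case $|W_k|>kF(W_k)$ for all large $k$.} Then $(W_k)$ is F\o lner and $|W_k|\to\infty$. Since $\chi_k/(\chi_k-1)$ is bounded, \eqref{key} implies $\mu^1_{W_k}(\mathcal D_{W_k})\ge e^{-o(|W_k|)}$. Fix $h>0$ and a finite set $D\ni o$. Markov's inequality, convexity in $h$ and monotonicity in the volume give, in turn,
\begin{align*}
h(1-4\ep)|W_k|-o(|W_k|)&\le\log\mu^1_{W_k}\big(e^{h|U|}\big)\le h\sum_{y\in W_k}\mu^1_{W_k,h}(\sigma_y=1)\\
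&\le h|W_k|\,\mu^1_{D,h}(\sigma_o=1)+o(|W_k|).
\end{align*}
Thus $\mu^1_{D,h}(\sigma_o=1)\ge1-4\ep$. Letting $h\to0$ and then $D\nearrow G$, we obtain $m(\beta)\ge1-4\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<\ep\le1/100$ and take $q$ with $2\log(q/2)>\beta_*$. Let
\[
\beta_t=\inf\{\beta:m(\beta)\ge1-4\ep\}.
\]
If $\beta_t$ were infinite, \eqref{chi} would give $\chi(\beta)\to1$ as $\beta\to\infty$. This is impossible, because $\chi$ is nondecreasing and larger than $1$. By right-continuity $m(\beta_t)\ge1-4\ep>1/2$, and then Lemma \ref{pressure} gives
\begin{equation}\label{lower}
\beta_t\ge2\log(q/2)>\beta_*.
\end{equation}
By Proposition \ref{dichotomy}, \eqref{chi} holds on $[\beta_*,\beta_t)$. By left-continuity it holds at $\beta_t$ too. So $\chi$ is finite on $(0,\beta_t]$.

Lemma \ref{diff} now shows that $m=1/q$ at every point of $(0,\beta_t)$ where $p$ is differentiable. These points are dense and $m$ is monotone, so $\beta_c=\beta_t$. At $\beta_c$ we have $\chi<\infty$ and $m>1/q$. By Lemma \ref{diff} again, $p$ is not differentiable there. This proves the three assertions. Since $\ep$ was arbitrary, $M(\beta_c)\to1$ as $q\to\infty$.

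Now let $G=\Z^d$. We have $F(W)=\sum_vJ(v)\,|\{x\in W:x+v\notin W\}|$. For nonempty $W$ and $v\ne0$ the cardinality is at least $1$, with equality only if $W$ is an arithmetic progression of difference $v$. If $|W|\ge2$, this happens for at most one pair $\pm v$. Hence $\psi(2)\ge2-2\max_vJ(v)$. Under \textbf{(A)} or \textbf{(B)} the support of $J$ is not a single pair $\pm v$, so $\psi(2)>1$.

Choose $\ep$ with $2\gamma\psi(2)>1$. Then \eqref{chi} and \eqref{lower} give $\chi(\beta_c)\to1$. Consequently
\[
\mathcal U^0(\beta_c)\le\tfrac12\big(1/q+\chi(\beta_c)-1\big)\to0,\qquad\mathcal U^1(\beta_c)\ge m(\beta_c)-\tfrac12\to\tfrac12.
\]
By Lemma \ref{diff}, and since the slopes of $p$ lie in $[0,1/2]$, the jump of $p'$ tends to $1/2$. Finally, Lemma \ref{pressure} and convexity give $\beta_c/2\le p(\beta_c)\le\log q+\beta_c\,\mathcal U^0(\beta_c)$. With \eqref{lower}, this shows that $\beta_c/(2\log q)\to1$.
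\end{proof}

\section{Concluding Remarks}

We have shown that the Koteck\'y--Shlosman theorem holds on $\Z^d$ for every summable translation-invariant ferromagnetic pair interaction that orders. For the unnormalized chain $J(r)=r^{-2}$, Theorem \ref{main} gives $\beta_c\sim6\pi^{-2}\log q$ and $M(\beta_c)\to1$. So the inequality $\beta_cM(\beta_c)^2\ge1$ of \cite{ACCN} is far from an equality when $q$ is large.

Our value of $q_0$ is very large. The theorem rules out the extension to all $q$ of the picture in \cite{Cardy,RD}, but it says nothing about the moderate values of $q$ simulated in \cite{BDD,RD}. Finding the smallest $q$ for which the inverse-square chain has a latent heat remains open. We have also not classified the Gibbs measures at $\beta_c$. It is natural to expect that, for large $q$, the only ergodic ones are the $q$ ordered states and the free state.

\end{document}
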